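# The critical dimension for continuity of solutions to the doubly nonlinear diffusion equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all $N\ge1$, $p>1$, $q>0$ for which bounded weak solutions of $\partial_t(|u|^{q-1}u)=\Delta_pu$ in $N$ space dimensions are continuous. This happens if and only if $(N-p)_+(p-2)(q+1-p)<p(p-1)^2$, and solutions are then Hölder continuous. The range is strictly larger than the optimal range for equations with measurable coefficients. The same condition characterizes the Liouville property for bounded ancient solutions.

## 1. Introduction

Put $\beta(s)=|s|^{q-1}s$, $b=\beta'$, $\mathcal A(z)=|z|^{p-2}z$ and $Q_r=B_r\times(-r^p,0)$. We study

$$\partial_t\beta(u)=\Delta_pu=\operatorname{div}\mathcal A(Du).\tag{1.1}$$

A *solution* is a locally bounded function $u\in L^p_{\rm loc}(W^{1,p}_{\rm loc})$, of arbitrary sign, satisfying (1.1) in distributions. It is *ancient* if it is defined on $\mathbb R^N\times(-\infty,0)$. Suprema and oscillations of measurable functions are essential. The equation is invariant under

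$$u\mapsto\pm Lu(Rx,L^{p-1-q}R^pt),\qquad L,R>0.\tag{1.2}$$

### Previous results

The continuity of solutions has been studied since the work of Ivanov, Porzio and Vespri in the 1990s. For Trudinger's equation, $q=p-1$, nonnegative solutions were shown to be Hölder continuous in [10, 11]. Hölder continuity of signed solutions is now known whenever $(p-2)(q+1-p)\le0$, by work of Bögelein, Duzaar, Liao and Schätzler [3, 4, 12, 13]. There remain the two *mixed regimes*

$$\text{(fast)}\quad p>2,\ q>p-1,\qquad\qquad\text{(slow)}\quad p<2,\ q<p-1.$$

In these regimes define

$$N_0=\begin{cases}pq/(q+1-p)&\text{(fast)},\\ p/(2-p)&\text{(slow)},\end{cases}\qquad N_*=p+\frac{p(p-1)^2}{(p-2)(q+1-p)}>N_0 .$$

The best previous results are the following.

* For $N<N_0$, Hölder continuity was proved by Ciani, Henriques, Savchenko, Skrypnik and Yevgenieva [6] for nonnegative solutions, and by Skrypnik [16] for signed ones. The nonnegative fast case is also due to Gianazza and Jesus; see [5].
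* Cassanello, Henriques, Kurki Schätzler and Liao [5] proved Hölder continuity for $N=N_0$. For $N>N_0$ they constructed bounded discontinuous solutions of equations with a *measurable coefficient*. For (1.1) itself they found explicit discontinuous solutions when $N=N_*$.

All these positive results allow measurable coefficients, so their methods cannot go beyond $N_0$. To our knowledge, the continuity problem for (1.1) was open for all $N>N_0$ with $N\ne N_*$.

### The result

**Theorem.** *Let $N\ge1$, $p>1$, $q>0$. The following are equivalent.*

* **(a)** $(N-p)_+(p-2)(q+1-p)<p(p-1)^2$.
* **(b)** *There are $C,\alpha>0$, depending only on $N,p,q$, such that every solution in $Q_1$ with $|u|\le1$ satisfies $\operatorname{osc}_{Q_r}u\le Cr^\alpha$ for $0<r\le1$.*
* **(c)** *Every solution has a continuous representative.*
* **(d)** *Every bounded ancient solution is constant.*

*If (a) fails, then (c) and (d) already fail for nonnegative, bounded, radial solutions.*

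Condition (a) always holds outside the mixed regimes. Inside them it says $N<N_*$. What is new is Hölder continuity and the Liouville theorem throughout $N_0<N<N_*$, and their failure for every $N>N_*$.

For example, when $N=4$ and $p=3$, continuity was known for $q\le8$, and we show that it holds exactly for $q<14$. When $N=3$ and $p=4/3$, it was known for $q\ge1/3$, and it holds exactly for $q>1/5$. Our exponent $\alpha$ comes from a compactness argument and is not explicit.

### Method

We follow the dichotomy of Kuusi, Laleoglu, Siljander and Urbano [10]. While the solution is near zero relative to its oscillation, one uses the homogeneity of the equation and a Harnack inequality. Once it separates from zero, the equation is of $p$-Laplace type.

In our range the usual Harnack inequality either fails or does not imply continuity [5]. We replace it by a differential Harnack inequality $u_t\ge\Phi(u)|Du|^p$, in the tradition of Aronson–Bénilan and Li–Yau. Instead of guessing $\Phi$, we study the *best possible* $\Phi$. Bochner's formula shows that it is a supersolution of the ordinary differential equation governing radial self-similar solutions. This step is in the spirit of the gradient comparison theorems of Kröger and Bakry–Qian. For $N<N_*$, a Pohozaev identity forces $\Phi\equiv\infty$. For $N\ge N_*$, the same ordinary differential equation produces the counterexamples.

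By (1.2) and translations, (b) implies (c) and (d). Outside the mixed regimes, (b) is the known result of [3, 4, 12, 13]. **From now on we assume (fast) or (slow).** We prove (b) for $N<N_*$ in Sections 3–6, and disprove (c) and (d) for $N\ge N_*$ in Section 7.

## 2. Tools

We use the following known results on

$$\partial_tw=\operatorname{div}\big(c(x,t)\mathcal A(Dw)\big),\qquad \Lambda^{-1}\le c\le\Lambda,\quad c\text{ measurable}.\tag{2.1}$$

**(T1)** [7, Chapters III, IV]. If $w$ solves (2.1) in $Q_1$ and $|w|\le1$, then $\operatorname{osc}_{Q_r}w\le Cr^{\alpha_0}$, with $C,\alpha_0>0$ depending on $N,p,\Lambda$.

**(T2)** [2, Theorem 1.1]. If $c$ is Hölder continuous and $w$ is a bounded solution, then $Dw$ is locally Hölder continuous. This holds for every $p>1$.

**(T3)** [8, Chapter 4, Propositions 4.1 and 5.1]. Given $k>0$, there are $k'>0$ and $0<\theta_1<\theta_2$, depending on $N,p,\Lambda,k$, with the following property. Let $w\ge0$ be an ancient supersolution, and let $s+\theta_2R^p<0$. If $w(\cdot,s)\ge k$ on at least half of the cube $K_R$ of side $R$, then $w\ge k'$ a.e. in $K_{2R}\times(s+\theta_1R^p,s+\theta_2R^p)$.

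**(T4)** Let $B$ be a ball, and let $c:\mathbb R\to[\Lambda^{-1},\Lambda]$ be continuous. Suppose that $w_0\in L^p(t_0,t_1;W^{1,p}(B))\cap C([t_0,t_1];L^2(B))$ and $\partial_tw_0\in L^{p'}(W^{-1,p'})$. Then $\partial_tw=\operatorname{div}(c(w)\mathcal A(Dw))$ has a weak solution with $w-w_0\in L^p(W_0^{1,p})\cap C(L^2)$ and $w(t_0)=w_0(t_0)$.

For a frozen coefficient, (T4) is the theory of monotone operators in $W^{1,p}_0\cap L^2$ [14, Chapter 2]. The dependence on $w$ is handled by Schauder's fixed point theorem in $L^1$ and the Aubin–Lions lemma.

If a solution $u$ of (1.1) has one sign and is locally bounded away from zero, then $\beta(u)$ locally solves (2.1) with $c=b(u)^{1-p}$. By (T1) and (T2), $u$ and $Du$ are then locally Hölder continuous. By the classical uniformly parabolic theory, $u$ is smooth on the open set $\{Du\ne0\}$.

We also need a standard chain rule (compare [1, 15]).

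**Lemma 2.1.** *Let $u\in L^p_{\rm loc}(W^{1,p}_{\rm loc})$, $|u|\le1$, and $\partial_t\beta(u)=\operatorname{div}V$ with $V\in L^{p'}_{\rm loc}$. Let $k=k(x)\in L^\infty\cap W^{1,p}_{\rm loc}$ and $H\in C^1(\mathbb R^2)$. Then, in distributions,*

$$\partial_t\int_k^uH(\sigma,k)b(\sigma)\,d\sigma=\operatorname{div}\big(H(u,k)V\big)-V\cdot D[H(u,k)].\tag{2.2}$$

*Moreover, $u$ is continuous in time with values in $L^1_{\rm loc}$.*

*Proof.* By linearity we may assume that $H$ is nondecreasing in $\sigma$ on the relevant range. The increment of the integral between times $t$ and $t+\delta$ then lies between the products of $H(u(t),k)$ and $H(u(t+\delta),k)$ with

$$\beta(u(t+\delta))-\beta(u(t))=\operatorname{div}\int_t^{t+\delta}V.$$

Multiply by a nonnegative test function, divide by $\delta$, and let $\delta\to0$. Both bounds converge to the right side of (2.2).

Now take $H=\sigma-k$ and $k=u(s)$. For a spatial cutoff $\zeta\ge0$ and a.e. $s<t$,

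$$c\int|u(t)-u(s)|^{q+2}\zeta\,dx\le\int_s^t\!\!\int|V(t')|\,\big|D\big(\zeta(u(t')-u(s))\big)\big|\,dx\,dt'.\tag{2.3}$$

The average of the right side over $s\in(t-\delta,t)$ is at most $2\|V\|_{p'}\|D(\zeta u)\|_p$, with norms taken over $\operatorname{supp}\zeta\times(t-\delta,t)$. This tends to zero locally uniformly in $t$. So the time averages of $u$ converge to $u$ in $L^\infty_{\rm loc}(L^1_{\rm loc})$, which proves continuity. ∎

For a solution with $|u|\le1$ and a constant $k\in[-1,1]$, approximating $H=\pm(\sigma-k)_\pm$ gives the energy estimate

$$\sup_t\int(u-k)_\pm^{q+2}\zeta^p+\iint|D(u-k)_\pm|^p\zeta^p\le C\iint_{\{(u-k)_\pm>0\}}\big(|D\zeta|^p+|\zeta_t|\big).\tag{2.4}$$

Here $0\le\zeta\le1$ vanishes near the parabolic boundary. Approximating a step function shows that $\max\{u,k\}$ is a subsolution and $\min\{u,k\}$ is a supersolution.

## 3. The ordinary differential equation

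For a real number $n>p$ put

$$j=\frac1{p-1},\qquad\lambda=\frac{n(p-1)}{n-p},\qquad\kappa=\frac1\lambda .$$

Then $j\lambda>1$. The number $\lambda$ decreases strictly with $n$ and equals $1+q(1-j)$ at $n=N_*$. Call $n>p$ *admissible* if we are in the fast case, or in the slow case with $\lambda<1$. All $n\ge N_*$ are admissible, as are all $n$ sufficiently close to $N_*$.

Consider positive, locally Lipschitz solutions of

$$\rho'=-WF^{-j},\qquad F'=b\rho^{-\lambda}\quad\text{on }(s_1,s_2),\qquad F(s_1+)=0,\quad\rho(s_2-)=0.\tag{3.1}$$

Here $(s_1,s_2)$ is a bounded subinterval of $(-\infty,0)$ in the fast case, and of $(0,\infty)$ in the slow case.

**Proposition 3.1.**

1. *If $n<N_*$ is admissible, (3.1) has no solution with $W$ positive and nonincreasing.*
2. *If $n\ge N_*$, (3.1) has a smooth solution with $W\equiv1$ on some such interval.*

*Proof.* Make the following substitutions.

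| | $\xi$ | $(X,Y)$ | $(a,\ell,m)$ | $(A,B)$ |
|---|---|---|---|---|
| fast | $-s$ | $(\rho,F)$ | $(j,\lambda,q)$ | $(W,1)$ |
| slow | $s^q$ | $(F,\rho)$ | $(\lambda,j,1/q)$ | $(1,W)$ |

In both cases we obtain, on a bounded interval $(\xi_1,\xi_2)\subset(0,\infty)$,

$$X'=AY^{-a},\qquad Y'=-Bm\xi^{m-1}X^{-\ell},\qquad X(\xi_1+)=0,\quad Y(\xi_2-)=0.$$

Here $0<a<1$ and $a\ell>1$. The function $A>0$ is nondecreasing, and $B>0$ is nonincreasing. With $m_*=(\ell-1)/(1-a)>\ell$, the difference $m-m_*$ has the sign of $n-N_*$.

Define the Pohozaev function

$$P=\frac{XY-\xi X'Y}{1-a}-\frac{\xi XY'}{\ell-1}.$$

It is locally of bounded variation, and the equations give

$$dP=\frac{m-m_*}{\ell-1}\,Bm\xi^{m-1}X^{1-\ell}\,d\xi-\frac{\xi Y^{1-a}}{1-a}\,dA+\frac{m\xi^mX^{1-\ell}}{\ell-1}\,dB.\tag{3.2}$$

*An a priori bound.* Work on an initial subinterval, where $A\le C$ and $B\ge c$. Since $Y$ decreases, $X\le C(\xi-\xi_1)Y^{-a}$. Hence

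$$(Y^{1-a\ell})'\ge c\,\xi^{m-1}(\xi-\xi_1)^{-\ell}.$$

As $Y^{1-a\ell}>0$, the right side must be integrable at $\xi_1$. Thus $\xi_1=0$, $m>\ell$ and $Y^{1-a\ell}\ge c\xi^{m-\ell}$. Also $|P|\le C\xi Y^{1-a}+C\xi^2|(Y^{1-a})'|$. Therefore

$$\frac1\xi\int_\xi^{2\xi}|P|\le C\xi Y(\xi)^{1-a}\le C\xi^{(1-a)(m_*-m)/(a\ell-1)}.\tag{3.3}$$

*Part 1.* Let $m<m_*$. By (3.2), $P$ is strictly decreasing, and by (3.3), $P(0+)=0$. So $P\le-c<0$ near $\xi_2$, which implies $X'Y\ge c'>0$ there. Since $B$ is bounded near $\xi_2$, we get $-Y'/Y\le CX^{-\ell}X'$. The right side is integrable up to $\xi_2$, because $X$ increases and $\ell>1$. This contradicts $Y(\xi_2-)=0$.

*Part 2.* Let $A=B=1$. If $m=m_*$, put $k=m-\ell$, so that $k+1=am$. Then

$$X=\xi(1-\xi^k)^{-1/k},\qquad Y=(1-\xi^k)^{m/k}$$

is a solution on $(0,1)$.

Let $m>m_*$. Since $m>\ell$, the map

$$Y\mapsto1-\int_0^\xi mz^{m-1}\Big(\int_0^zY^{-a}\Big)^{-\ell}dz$$

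is a contraction of $\{Y\in C[0,\delta]:\frac12\le Y\le1\}$ for small $\delta$. This gives a solution with $X(0)=0$, $Y(0)=1$ and $P(0+)=0$. It continues until $Y$ tends to zero. By (3.2), $P$ is positive and increasing. If the solution existed on all of $(0,\infty)$, then (3.3) would hold for every $\xi$, with a negative exponent. This is impossible, so $Y$ tends to zero at a finite $\xi_2$. ∎

## 4. A differential Harnack inequality

In Sections 4–6 we assume $N<N_*$ and fix an admissible $n\in[N,N_*)$. Put

$$I=(-1,0)\ \text{ (fast)},\qquad I=(0,1)\ \text{ (slow)}.$$

In both cases $b$ is strictly decreasing on $I$. Let $\mathcal S$ be the class of continuous solutions, defined near $\overline{Q_1}$, that take values in $I$ and are nondecreasing in $t$.

**Proposition 4.1.** *For every compact interval $J\subset I$ and every $K>0$ there is $C=C(N,p,q,J,K)$ such that every $u\in\mathcal S$ satisfies*

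$$K|Du|^p\le u_t+C\qquad\text{in }Q_{1/2}\cap\{u\in J,\ Du\neq0\}.$$

Fix a smooth cutoff $0\le\zeta\le1$ that equals $1$ on $Q_{1/2}$ and vanishes near the parabolic boundary of $Q_1$. For $u\in\mathcal S$ let $\mathcal R(u)=\overline{Q_1}\cap\{\zeta|Du|>0\}$. On this set define

$$g=|Du|^p,\qquad h=u_t\ge0,\qquad\vartheta=\frac hg,\qquad\tau=\frac1{\zeta|Du|},\qquad\nu=\frac{Du}{|Du|}.$$

For a positive $C^2$ function $\psi$ put

$$Z_\psi=\zeta^p\big(\psi(u)g-h\big)=\tau^{-p}\big(\psi(u)-\vartheta\big).$$

We have $Z_\psi\le\psi(u)\zeta^pg$, and $\zeta^pg$ is continuous on $\overline{Q_1}$. Hence, for compact $J\subset I$, the supremum of $Z_\psi$ over $\mathcal R(u)\cap\{u\in J\}$ is attained whenever it is positive.

**Lemma 4.2.** *At a positive local maximum of $Z_\psi$ in $\mathcal R(u)$, there is a symmetric $N\times N$ matrix $M$ with $\operatorname{tr}M=b\vartheta$ such that*

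$$\begin{aligned}p|M|^2+2p\frac{\psi'}\psi M_{\nu\nu}+(p-1)\frac{\psi''}\psi&+pb'\vartheta+(p-2)b\vartheta\frac{\psi'}\psi-\frac{b'\vartheta^2}\psi\\ &\le C\big(b\tau^p+\tau^2+|M|\tau\big).\end{aligned}\tag{4.1}$$

*Here $b$, $\psi$ and their derivatives are evaluated at $u$, $|M|$ is the Hilbert–Schmidt norm, and $C=C(N,p)$.*

*Proof.* We use the Bochner formula for the linearized $p$-Laplacian, as in [9]. Put

$$\mathbf a=|Du|^{p-2}\big(\mathrm{Id}+(p-2)\nu\otimes\nu\big),\qquad\Box=b(u)\partial_t-\operatorname{div}(\mathbf aD\,\cdot\,),\qquad S=\mathbf a^{1/2}D^2u\,\mathbf a^{1/2}.$$

Then $\operatorname{tr}S=\Delta_pu=bh$. Write $\mathcal A=\mathcal A(Du)$. From $\mathbf aDg=p(\mathcal A\cdot D)\mathcal A$ we get

$$\operatorname{div}(\mathbf aDg)=p|S|^2+p\mathcal A\cdot D(bh).$$

Together with $g_t=p\mathcal A\cdot Dh$, the equation and its time derivative, this gives

$$\Box g=-p|S|^2-pb'hg,\qquad\Box u=(2-p)bh,\qquad\Box h=-b'h^2.$$

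Also $\mathbf aDu\cdot Du=(p-1)g$ and $\mathbf aDu\cdot Dg=pgS_{\nu\nu}$. Thus $G=\psi(u)g-h$ satisfies

$$-\Box G=p\psi|S|^2+2p\psi'gS_{\nu\nu}+(p-1)\psi''g^2+p\psi b'hg+(p-2)b\psi'hg-b'h^2.$$

Let $\eta=\zeta^p$. At the maximum, $\Box(\eta G)\ge0$, $DG=-GD\eta/\eta$ and $0<G\le\psi g$. Using $|D\mathbf a|\le C|S|/|Du|$, we find

$$-\Box G\le G\Big(\frac{\Box\eta}\eta+\frac{2\mathbf aD\eta\cdot D\eta}{\eta^2}\Big)\le C\psi g\Big(\frac b\zeta+\frac{|Du|^{p-2}}{\zeta^2}+\frac{|S|}{\zeta|Du|}\Big).$$

Divide by $\psi g^2$ and set $M=S/g$. ∎

Define the optimal Harnack function $\Phi:I\to[0,\infty]$ by

$$\Phi(s)=\lim_{\delta\downarrow0}\ \inf\big\{\vartheta(z):\ u\in\mathcal S,\ z\in\mathcal R(u),\ |u(z)-s|<\delta,\ \tau(z)<\delta\big\},$$

with $\inf\emptyset=\infty$. It is lower semicontinuous. If Proposition 4.1 failed, there would be solutions and points with $u\in J$, $\vartheta<K$ and $\tau\to0$. So it suffices to prove $\Phi\equiv\infty$.

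**Lemma 4.3.** *Let $d(s)=|s|(1-|s|)$. There are $\varepsilon,\gamma>0$ such that $\Phi\ge\varepsilon d^{-\gamma}$ on $I$.*

*Proof.* Take $\gamma=\min\{q,\frac{p-1}{4p}\}$ and $\psi=\varepsilon d^{-\gamma}$. Then

$$\frac{\psi'}\psi=-\gamma\frac{d'}d,\qquad\frac{\psi''}\psi=\gamma(\gamma+1)\frac{d'^2}{d^2}+\frac{2\gamma}d,\qquad d'^2+4d=1.$$

By Young's inequality, the first three terms of (4.1) sum to at least

$$\frac p2|M|^2+\frac{(p-1)\gamma}{2d^2}.$$

We have $b\le Cd^{\gamma-1}$, $|b'|\le Cd^{\gamma-2}$, and $0\le\vartheta<\psi$ at a positive maximum. So the other three terms are bounded in absolute value by $C\varepsilon d^{-2}$.

Fix $\varepsilon$ small. At a positive maximum of $Z_\psi$ we obtain $d^{-2}\le C(d^{\gamma-1}\tau^p+\tau^2)$. Hence $\tau^{-p}\le C(d^{1+\gamma}+d^p)\le Cd^\gamma$, and $Z_\psi\le C$ at that point. Therefore $\vartheta\ge\psi(u)-C\tau^p$ throughout $\mathcal R(u)$, with $C$ independent of $u$. ∎

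**Lemma 4.4.** *Suppose a $C^2$ function $\psi$ touches $\Phi$ from below at $s_0\in I$. Put $y=b\psi$ and $e=y+\psi'/\psi$. Then*

$$e'+jye\le\kappa e^2\qquad\text{at }s_0.\tag{4.2}$$

*Proof.* After subtracting $(s-s_0)^4$ from $\psi$, we may assume $0<\psi<\Phi$ on $J\setminus\{s_0\}$, where $J\subset I$ is a compact interval centred at $s_0$. Let $\delta>0$ be so small that $\psi+\delta<\Phi$ at the endpoints of $J$.

By the definition of $\Phi(s_0)$, there are $u_i\in\mathcal S$ for which the maximum of $Z_{\psi+\delta}$ over $\mathcal R(u_i)\cap\{u_i\in J\}$ tends to infinity. At the maximum points $z_i$ we have $\tau\to0$. Along a subsequence, $u_i(z_i)\to s_\delta$ and $\vartheta(z_i)\to\vartheta_\delta$, where

$$\Phi(s_\delta)\le\vartheta_\delta\le\psi(s_\delta)+\delta.$$

So $s_\delta$ is interior to $J$, and Lemma 4.2 applies at $z_i$ for large $i$. By (4.1), the matrices $M$ stay bounded. Moreover, lower semicontinuity gives $s_\delta\to s_0$ and $\vartheta_\delta\to\psi(s_0)$ as $\delta\to0$.

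For every real $\omega$,

$$|M|^2+2\omega M_{\nu\nu}=|M+\omega\,\nu\otimes\nu|^2-\omega^2\ge\frac{(b\vartheta+\omega)^2}n-\omega^2.$$

Insert this into (4.1), and let first $i\to\infty$ and then $\delta\to0$. With $\omega=\psi'/\psi$, we get at $s_0$

$$\frac pne^2-\omega^2+(p-1)\omega'+(p-1)b'\psi+(p-2)y\omega\le0.$$

Since $y'=b'\psi+y\omega$, the left side equals $(p-1)e'+ye-(1-p/n)e^2$. Divide by $p-1$. ∎

*Proof of Proposition 4.1.* Put $\sigma=\Phi^{-\kappa}$. This function is upper semicontinuous. By Lemma 4.3 it is bounded and tends to zero at both ends of $I$. We must show $\sigma\equiv0$.

*Step 1: regularity of $\sigma$.* Let $\chi\in C^2$ touch $\sigma$ from above at a point where $\sigma>0$. Apply (4.2) to $\psi=\chi^{-\lambda}$. The terms quadratic in $\chi'$ cancel, leaving

$$\lambda\frac{\chi''}\chi\ge y'+(j-\kappa)y^2+2y\frac{\chi'}\chi,\qquad y=b\chi^{-\lambda}.$$

Given a compact interval $J\subset I$ and $\delta>0$, it follows that

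$$\chi''\ge-C(1+|\chi'|)\tag{4.3}$$

at touching points in $J\cap\{\sigma\ge\delta\}$.

Take $r<1/(2C)$ and $L\ge\max\{1,2\sup\sigma/r\}$. On any interval $[s_0-r,s_0+r]\subset J$ we have

$$\sigma(s)\le\max\{\sigma(s_0),\delta\}+L\Big(|s-s_0|-\frac{|s-s_0|^2}{2r}\Big).$$

Otherwise the difference would have a positive interior maximum at some $s\ne s_0$, contradicting (4.3). Thus $\max\{\sigma,\delta\}$ is locally Lipschitz for every $\delta>0$. In particular, $\sigma$ is continuous.

On $\{\sigma>0\}$, (4.3) now gives $\sigma''\ge-C$ locally in the viscosity sense, so $\sigma$ is locally semiconvex. Its distributional second derivative is therefore a measure with nonnegative singular part. At almost every point $\sigma$ has a second order Taylor expansion, and (4.2) applies there. Consequently $y=b\Phi$ and $e=y-\lambda\sigma'/\sigma$ satisfy

$$de\le(\kappa e^2-jye)\,ds\qquad\text{as measures on }\{\sigma>0\}.\tag{4.4}$$

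*Step 2: reduction to (3.1).* Suppose $(s_1,s_2)$ is a component of $\{\sigma>0\}$. Then $\sigma\to0$ at both of its ends. Let $F>0$ solve $F'=yF$, and put

$$\rho=\sigma F^{-\kappa},\qquad W=-F^j\rho'.$$

Then $F'=b\rho^{-\lambda}$, $\rho'=-\kappa e\rho$ and $W=\kappa F^j\rho e$. By (4.4),

$$dW=\kappa F^j\rho\,\big(de+(jye-\kappa e^2)\,ds\big)\le0.$$

Since $F$ increases, $\rho(s_2-)=0$. If $W\le0$ somewhere, then $\rho$ would be nondecreasing from that point on, which is impossible. So $W>0$ and $\rho$ decreases. It follows that $F^\kappa=\sigma/\rho\to0$ at $s_1$.

We have obtained a solution of (3.1), contrary to Proposition 3.1. Hence $\sigma\equiv0$. ∎

We shall use the proposition in integrated form. Let $T_J$ be the projection of $\mathbb R$ onto $J$. Let $v$ be a continuous solution near $\overline{Q_R}$, with values in $I$ and nondecreasing in $t$. Rescaling and integrating gives, for $r\le R/2$,

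$$K\iint_{Q_r}|DT_J(v)|^p\le|B_r|+C(J,K)R^{-p}|Q_r|.\tag{4.5}$$

## 5. The Liouville theorem

We now show that (4.5) applies to every bounded ancient solution, after normalization.

**Lemma 5.1.** *A bounded ancient solution does not change sign.*

*Proof.* Suppose $\mu_-=\inf u<0<\mu_+=\sup u$. The functions

$$w_+=\beta(\mu_+)-\beta(\max\{u,\mu_+/2\}),\qquad w_-=\beta(\min\{u,\mu_-/2\})-\beta(\mu_-)$$

are nonnegative supersolutions of equations of type (2.1). Both have infimum zero, and $\max\{w_+,w_-\}\ge k$ for some $k>0$.

Apply (T3) at $s=-R^{-1}-\theta_2R^p$. One of $w_\pm$ is at least $k'$ on

$$K_{2R}\times\big(-R^{-1}-(\theta_2-\theta_1)R^p,\,-R^{-1}\big).$$

The same function occurs along a sequence $R\to\infty$. Its infimum is then at least $k'$, a contradiction. ∎

By (1.2), we may now assume that $u$ takes values in $\overline I$ and that $|u|\le\frac12$.

**Lemma 5.2.** *Such an ancient solution is nondecreasing in $t$.*

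*Proof.* We double the time variable, following Kruzhkov and Otto [15]. For $s<t<0$ write

$$u=u(x,t),\qquad\tilde u=u(x,s),\qquad w=(\tilde u-u)_+,$$

$$V=\mathcal A(D\tilde u)-\mathcal A(Du),\qquad\mathcal D=V\cdot(D\tilde u-Du)\ge0.$$

Fix a large $r>p$. Where $w>0$, put

$$E_1=\int_u^{\tilde u}(\sigma-u)^rb(\sigma)\,d\sigma,\qquad E_2=\int_u^{\tilde u}(\tilde u-\sigma)^rb(\sigma)\,d\sigma,$$

and set both equal to zero elsewhere. Applying (2.2) in each time variable gives

$$\partial_sE_1+\partial_tE_2+rw^{r-1}\mathcal D=\operatorname{div}(w^rV).\tag{5.1}$$

Clearly $E_2\le w^r$. Since $b$ decreases on $I$ and $|b'(\sigma)|\ge c|\sigma|^q$,

$$E_2-E_1=\int_0^{w/2}\big[(w-\theta)^r-\theta^r\big]\big[b(u+\theta)-b(\tilde u-\theta)\big]d\theta\ge cw^{r+q+2}.$$

For the last inequality, restrict the integral to $\theta<w/4$.

For $0<\varepsilon<\frac12$, let $\langle f\rangle$ denote the integral of $f$ over $\{x\in\mathbb R^N,\ s<t<0\}$ with weight $\exp(s-t+\varepsilon t-\varepsilon|x|)$. By (2.4), the energy of $u$ on unit cylinders is uniformly bounded. Hence all integrals below converge, and this weight may be used as a test function.

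Integrate (5.1) against the weight. The boundary terms at $s=t$ vanish, and the one at $t=0$ is nonnegative. We get

$$\langle cw^{r+q+2}+w^{r-1}\mathcal D\rangle\le\varepsilon\langle w^r+w^r|V|\rangle.\tag{5.2}$$

We claim that, with $C$ independent of $\varepsilon$,

$$\langle w^r|V|\rangle\le C\langle w^{r-1}\mathcal D+w^{r+1-p}\rangle.\tag{5.3}$$

For $p<2$ this follows from $|V|^{p'}\le C\mathcal D$. For $p>2$, on $\{w>0\}$ we have

$$\mathcal D\ge c\big(|Du|^{p-2}|Dw|^2+|Dw|^p\big),\qquad|V|\le C\big(|Du|^{p-1}+1+\mathcal D\big).$$

Also $w^r|Du|^{p-1}\le w^{r+1}|Du|^p+w^{r+1-p}$, so it remains to bound $\langle w^{r+1}|Du|^p\rangle$. Apply (2.2) in $t$, with $k=\tilde u$ and $H=(\sigma-1)(k-\sigma)_+^{r+1}$. The primitive in (2.2) is nonnegative and vanishes at $t=s$, and the weight decreases in $t$. So the time term can be dropped, which gives

$$\langle w^{r+1}|Du|^p\rangle\le C\langle w^r|Du|^{p-1}|Dw|+w^{r+1}|Du|^{p-1}\rangle.$$

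By Young's inequality, $\langle w^{r+1}|Du|^p\rangle\le C\langle w^{r-1}\mathcal D+w^{r+1}\rangle$. This proves (5.3).

For small $\varepsilon$, (5.2) and (5.3) yield $\langle w^{r+q+2}\rangle\le C\varepsilon\langle w^{r+1-p}\rangle$. Since $\langle1\rangle=C\varepsilon^{-N-1}$, Hölder's inequality gives

$$\langle w^{r+q+2}\rangle\le C\varepsilon^{\frac{r+q+2}{p+q+1}-N-1}.$$

Choose $r$ so that the exponent is positive, and let $\varepsilon\downarrow0$. By monotone convergence, $w=0$. ∎

In the slow case $u$ may have a free boundary, where continuity is not yet known. We avoid it by approximation.

**Lemma 5.3.** *In the slow case, let $u$ be as above, and let $Q=B\times(t_0,t_1)$ with $B$ a ball and $t_0<t_1<0$. For $0<\varepsilon<\frac12$ there are solutions $v_\varepsilon$ in $Q$, nondecreasing in $t$, such that $\varepsilon\le v_\varepsilon\le\frac12+\varepsilon$ and $v_\varepsilon\to u$ in $L^1(Q)$ as $\varepsilon\to0$.*

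*Proof.* Put $U=u+\varepsilon$. The function $s\mapsto\beta(s)-\beta(s+\varepsilon)$ is increasing on $[0,\infty)$, with values in $[-\varepsilon^q,0]$. By Lemma 5.2,

$$\mathfrak m=\partial_t\big(\beta(u)-\beta(U)\big)$$

is a nonnegative measure with $\mathfrak m(Q)\le\varepsilon^q|B|$. We have

$$\partial_t\beta(U)-\Delta_pU=-\mathfrak m,\qquad0\le\partial_t\beta(U)\le\Delta_pu.$$

For $\varphi\in C_c^\infty(Q)$, the second relation gives

$$|\langle\partial_t\beta(U),\varphi\rangle|\le\langle\Delta_pu,|\varphi|\rangle\le C\|D\varphi\|_p,$$

where the brackets now denote duality. So $\partial_t\beta(U)\in L^{p'}(W^{-1,p'})$.

Extend $\beta|_{[\varepsilon,1]}$ to a function $\tilde\beta$ on $\mathbb R$ whose derivative is Lipschitz and lies between positive constants. By (T4), there is $v$ solving $\partial_t\tilde\beta(v)=\Delta_pv$ with initial and lateral data $U$.

We use the following comparison estimate. Let $v_1,v_2\in L^p(W^{1,p}(B))\cap C(L^1(B))$ and $z=\tilde\beta(v_1)-\tilde\beta(v_2)$. Suppose that $z_+\in L^p(W^{1,p}_0)$ and $\partial_tz-\Delta_pv_1+\Delta_pv_2\le\mathfrak n$ for a finite measure $\mathfrak n\ge0$. Then

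$$\int_Bz_+(t)\le\int_Bz_+(t_0)+\mathfrak n(Q).\tag{5.4}$$

To prove this, test with $\min\{z_+/\delta,1\}$, using Steklov averages. The measure contributes at most $\mathfrak n(Q)$. On $\{0<z<\delta\}$,

$$Dz=\tilde\beta'(v_1)(Dv_1-Dv_2)+O(\delta)Dv_2.$$

By monotonicity of $\mathcal A$, the elliptic term is therefore at least $-C\iint_{\{0<z<\delta\}}(|Dv_1|+|Dv_2|)^p$. This tends to zero with $\delta$, and (5.4) follows.

Comparing $v$ with $U$ in both directions, and with a constant, gives

$$U\le v\le\tfrac12+\varepsilon,\qquad\int_B\big(\beta(v)-\beta(U)\big)(t)\,dx\le\varepsilon^q|B|.$$

So $v_\varepsilon=v$ solves (1.1) and converges to $u$. Finally, $v(t+\delta)\ge U(t+\delta)\ge U(t)$. Thus $v(\cdot,\cdot+\delta)\ge v$ on the parabolic boundary, and (5.4) shows that $v$ is nondecreasing in $t$. ∎

**Proposition 5.4.** *If $N<N_*$, every bounded ancient solution is constant.*

*Proof.* Normalize $u$ as above.

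In the slow case, apply (4.5) to the solutions of Lemma 5.3, which are continuous by (T1). By lower semicontinuity of the energy, (4.5) holds for $u$ on every translate of $Q_R$ with top time below $0$.

In the fast case, suppose $u\not\equiv0$ and let $T=\sup\{t:u(\cdot,t)\not\equiv0\}$. By Lemma 5.2, for a.e. $t<T$ the function $-u(\cdot,t)$ is a nonnegative, nonzero weak supersolution of the elliptic $p$-Laplace equation. By the elliptic weak Harnack inequality, it is locally bounded away from zero. By monotonicity, the same bound holds at all earlier times. Thus $u$ is continuous with values in $I$ for $t<T$, and (4.5) holds on every translate of $Q_R$ with top time below $T$. For $T<t<0$ we have $u=0$.

In either case, let $R\to\infty$ and then $K\to\infty$ in (4.5). We obtain $DT_J(u)=0$ for every compact interval $J\subset I$. Since also $Du=0$ a.e. on $\{u=0\}$, we have $Du=0$ a.e. By (1.1), $u$ is constant. ∎

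## 6. Hölder continuity for $N<N_*$

**Lemma 6.1.** *There is $\delta=\delta(N,p,q)\in(0,1)$ such that every solution in $Q_1$ with $|u|\le1$ satisfies $\operatorname{osc}_{Q_\delta}u\le\frac14$.*

*Proof.* Otherwise, rescaling gives solutions $u_i$ in $Q_{R_i}$, with $R_i\to\infty$, such that $|u_i|\le1$ and $\operatorname{osc}_{Q_{1/2}}u_i>\frac14$.

By (2.4), $Du_i$ is bounded in $L^p(Q_R)$ for each $R$. Integrating (2.3) gives $\iint|u_i(t)-u_i(t-h)|^{q+2}\le Ch$ on compact sets. So, along a subsequence and on each $Q_R$, we have $u_i\to u$ in $L^p$, $Du_i\rightharpoonup Du$ in $L^p$, and $\mathcal A(Du_i)\rightharpoonup V$ in $L^{p'}$. The limit satisfies $\partial_t\beta(u)=\operatorname{div}V$.

Apply (2.2) with $H=\sigma$ and $k=0$, both to $u_i$ and to $u$. It shows that $\mathcal A(Du_i)\cdot Du_i\to V\cdot Du$ in distributions. Hence $(V-\mathcal A(z))\cdot(Du-z)\ge0$ a.e. for all $z\in\mathbb R^N$, and so $V=\mathcal A(Du)$. By Proposition 5.4, $u$ is a constant $c$.

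We finish with De Giorgi's iteration. Put

$$k_l=c+\tfrac18-2^{-l-4},\qquad r_l=\tfrac12+2^{-l-1},\qquad E_l=Q_{r_l}\cap\{u_i>k_l\}.$$

With standard cutoffs $\zeta_l$ between $Q_{r_{l+1}}$ and $Q_{r_l}$, (2.4) gives

$$\sup_t|E_{l+1}(t)|+\iint\big|D\big(\zeta_l(u_i-k_l)_+\big)\big|\le C^{l+1}|E_l|.$$

The $W^{1,1}$ Sobolev inequality on time slices then yields $|E_{l+1}|\le C^{l+1}|E_l|^{1+1/N}$. Since $|E_0|\to0$ as $i\to\infty$, for large $i$ we have $|E_l|\to0$ as $l\to\infty$. That is, $u_i\le c+\frac18$ in $Q_{1/2}$. In the same way $u_i\ge c-\frac18$ there, a contradiction. ∎

*Proof of (b).* By Lemma 6.1, one of two cases occurs, as in [10].

*Case I: $|u|\le\frac12$ in $Q_\delta$.* Fix $\theta\in(0,\delta]$ with $2^{p-1-q}\theta^p\le\delta^p$. Then

$$u_1(x,t)=2u(\theta x,2^{p-1-q}\theta^pt)$$

is again a solution in $Q_1$ with $|u_1|\le1$, and we repeat the argument with $u_1$.

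*Case II: $u$ has one sign and $|u|\ge\frac14$ in $Q_\delta$.* Then (T1), applied to $\beta(u)$, gives $\operatorname{osc}_{Q_r}u\le Cr^{\alpha_0}$ for all $r\le1$, with constants depending only on $N,p,q$.

Put $\varrho=\theta\min\{1,2^{(p-1-q)/p}\}$. If Case I occurs $i$ times in succession, producing $u_1,\dots,u_i$, then

$$\operatorname{osc}_{Q_{\varrho^ir}}u\le2^{-i}\operatorname{osc}_{Q_r}u_i\qquad(0<r\le1).$$

Either this continues forever, or some $u_i$ falls under Case II. In both situations (b) follows, with $\alpha=\min\{\alpha_0,\log2/\log(1/\varrho)\}$. ∎

## 7. Discontinuous solutions for $N\ge N_*$

Examples for $N=N_*$ are due to [5]. The following construction covers all $N\ge N_*$.

Take the solution of (3.1) with $n=N$ and $W\equiv1$. Put

$$\mu=\frac{N-p}{p-1},\qquad c_1=(p\mu^{p-1})^{1/p},\qquad r(s)=c_1\rho(s)^{-1/\mu}.$$

The function $r$ maps $(s_1,s_2)$ increasingly onto $(r_0,\infty)$ for some $r_0\ge0$. Let $f$ be its inverse, extended by $f=s_1$ on $[0,r_0]$. Since $\lambda\mu=N$, the system (3.1) gives, for $r>r_0$,

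$$r^{N-1}f'(r)^{p-1}=\frac{c_1^N}pF(f(r)),\qquad\frac d{dr}F(f(r))=\Big(\frac r{c_1}\Big)^N\frac d{dr}\beta(f(r)).$$

As $F(s_1+)=0$, it follows that

$$r^{N-1}f'(r)^{p-1}=\frac1p\int_0^rz^N(\beta\circ f)'(z)\,dz\qquad\text{for all }r>0.\tag{7.1}$$

The right side is continuous and $O(r^N)$. So $f\in C^1[0,\infty)$ and $f'(0)=0$. Define

$$u(x,t)=\begin{cases}f\big(|x|(-t)^{-1/p}\big),&t<0,\\ s_2,&t\ge0.\end{cases}$$

For $t<0$ and $r=|x|(-t)^{-1/p}$, (7.1) shows that both sides of (1.1) equal $r(\beta\circ f)'(r)/(p|t|)$. Thus $u$ is a bounded, nonconstant ancient solution, and (d) fails.

By (2.4) and (1.2), $Du\in L^p(Q_R)$ for every $R$. Also $u(\cdot,t)\to s_2$ boundedly and a.e. as $t\uparrow0$. Hence $u$ is a solution across $t=0$, in all of $\mathbb R^{N+1}$. By self-similarity, its essential oscillation in every neighbourhood of the origin equals $s_2-s_1>0$. So (c) fails.

In the slow case $u\ge0$, and in the fast case $-u\ge0$. This completes the proof of the Theorem. ∎
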